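\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\Ex{\mathbb{E}}
\newcommand\one{\mathbf{1}}
\newcommand\Rind{R_{\mathrm{ind}}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Induced Ramsey properties and tilings beyond random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call an $n$-vertex graph $C$-Ramsey if it has no clique or independent set of size greater than $C\log n$. In 1999, Pr\"omel and R\"odl showed that such a graph contains an induced copy of every graph on $c\log n$ vertices. In 2025, Arag\~ao, Campos, Dahia, Filipe, and Marciano settled a conjecture of Erd\H{o}s by showing that a random graph contains monochromatic induced copies of all these graphs in every $r$-colouring of its edges. In this paper, we prove a common strengthening: \emph{every} $C$-Ramsey graph has the second property. The proof is short, and it also shows that Paley graphs of order at least $(4r)^{12rk}$ are induced Ramsey graphs for all $k$-vertex graphs, so the exponential bound is attained explicitly. We further extend the tiling theorem of Burr, Erd\H{o}s, and Spencer to induced tiles of logarithmic size in pseudorandom graphs.
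\end{abstract}

\maketitle

\section{Introduction}

Ramsey's theorem finds a monochromatic copy of any given graph in every edge-colouring of a large complete graph. Much of modern Ramsey theory asks which other host graphs share this property, and what more they can offer. For example, a host with many non-edges may contain a monochromatic copy that is also \emph{induced}. The \emph{induced Ramsey number} $\Rind(H;r)$ is the least order of a graph $\Gamma$ such that every $r$-colouring of $E(\Gamma)$ contains an induced copy of $H$ whose edges all have the same colour.

These numbers are finite, by work of Deuber~\cite{Deuber}, of Erd\H{o}s, Hajnal, and P\'osa~\cite{EHP}, and of R\"odl~\cite{Rodl}. Erd\H{o}s~\cite{E75} conjectured that $\Rind(H;2)\le 2^{O(k)}$ for every graph $H$ on $k$ vertices. Kohayakawa, Pr\"omel, and R\"odl~\cite{KPR} proved the bound $2^{O(k\log^2k)}$, and Fox and Sudakov~\cite{FS08} obtained it with any sufficiently pseudorandom host. Conlon, Fox, and Sudakov~\cite{CFS} improved the bound for pseudorandom hosts to $2^{O(k\log k)}$. For three or more colours, the bounds of Fox and Sudakov~\cite{FS09} and of Balogh and Samotij~\cite{BaS} had exponents at least quadratic in $k$.

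The conjecture was recently proved using hypergraph containers. Let us say that $\Gamma$ is \emph{$(k,r)$-universal} if every $r$-colouring of $E(\Gamma)$ has a colour in which every graph on $k$ vertices appears as a monochromatic induced copy.

\begin{theorem}[Arag\~ao, Campos, Dahia, Filipe, and Marciano~\cite{ACDFM}]\label{thm:ACDFM}
There is a constant $K$ such that $\Rind(H;r)\le r^{Krk}$ for every $r\ge2$ and every graph $H$ on $k$ vertices.
\end{theorem}

The host in Theorem~\ref{thm:ACDFM} is the random graph $\mathbb G(n,1/2)$. Its randomness is used in an essential way, since the proof takes union bounds over colourings.

The Ramsey theory of tilings has followed a similar path. Let $H$ have $k$ vertices, none of them isolated, and independence number $\alpha$. Burr, Erd\H{o}s, and Spencer~\cite{BES} showed that the number of disjoint copies of $H$ in a single colour that is guaranteed in a $2$-colouring of $K_n$ is $n/(2k-\alpha)+O_H(1)$. Buci\'c and Sudakov~\cite{BS} showed that their exact formula applies as soon as $n\ge 2^{O(k)}$. The result was transferred to random graphs as follows, where $m_2(H)$ denotes the usual $2$-density.

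\begin{theorem}[Arag\~ao, Cheng, Filipe, Miyazaki, Peng, and Yan~\cite{ACFMPY}]\label{thm:source}
For every such $H$ and every $\varepsilon>0$, there is $K>0$ such that if $p\ge Kn^{-1/\max\{m_2(H),1\}}$, then with high probability every $2$-colouring of $\mathbb G(n,p)$ contains $n/(2k-\alpha)-\varepsilon n$ disjoint copies of $H$ in one colour.
\end{theorem}

This proof also uses containers. Related results, including versions for more colours, are due to Freschi, Martin, and Treglown~\cite{FMT} and to Liu, Turevskii, Wang, and Yan~\cite{LTWY}. Both theorems above raise the same question.

\begin{question}\label{q:main}
Which deterministic properties of a host graph force the Ramsey properties of the random graph?
\end{question}

For a fixed graph $H$, the regularity method gives answers in terms of pseudorandomness; see Conlon, Fox, and Zhao~\cite{CFZ} and the survey~\cite{Conlon}. We answer Question~\ref{q:main} for graphs $H$ on as many as $c\log n$ vertices, which is the largest possible order of magnitude.

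\subsection{Ramsey theory in deterministic host graphs}
An $n$-vertex graph is \emph{$C$-Ramsey} if its cliques and independent sets all have size at most $C\log n$, where logarithms are natural. Erd\H{o}s~\cite{E47} showed that almost every graph is $3$-Ramsey. Pr\"omel and R\"odl~\cite{PR} proved that every $C$-Ramsey graph contains all graphs on $c(C)\log n$ vertices as induced subgraphs. Our main result says that this remains true when the edges are coloured. Thus the only property of the random graph needed in Theorem~\ref{thm:ACDFM} is that it has no large clique or independent set.

\begin{theorem}\label{thm:main}
Let $r\ge2$ and $C\ge3$. Every $C$-Ramsey graph on $n$ vertices is $(k,r)$-universal for all
\[
k\le \frac{\log n}{10^4\, r\log(rC)\log C}.
\]
\end{theorem}

Taking $C=3$ recovers Theorem~\ref{thm:ACDFM}, and ignoring the colours recovers the theorem of Pr\"omel and R\"odl. The dependence on $n$ is optimal. The dependence on $r$ is optimal up to the factor $\log r$, because the $r$-colour Ramsey number of $K_k$ is at least $2^{\Omega(rk)}$ for $k\ge3$~\cite{Lefmann}. Since $C$ may grow with $n$, the theorem is also a coloured version of a result of Fox and Sudakov~\cite{FS08}, which interpolates between the theorems of Pr\"omel and R\"odl and of Erd\H{o}s and Hajnal~\cite{EH}.

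We deduce Theorem~\ref{thm:main} from a statement about edge densities. For vertex sets $X$ and $Y$, not necessarily disjoint, let $e_\Gamma(X,Y)$ count the pairs $(x,y)\in X\times Y$ with $xy\in E(\Gamma)$.

\begin{definition}
Let $s\ge1$ and $0<\delta\le1/2$. A graph $\Gamma$ is \emph{$(s,\delta)$-dense} if $e_\Gamma(X,Y)\ge\delta|X||Y|$ whenever $|X|,|Y|\ge s$. It is \emph{$(s,\delta)$-mixed} if both $\Gamma$ and its complement $\overline\Gamma$ are $(s,\delta)$-dense.
\end{definition}

\begin{theorem}\label{thm:mixed}
Let $r\ge2$. Every $(s,\delta)$-mixed graph on $n\ge (r/\delta)^{5rk}s$ vertices is $(k,r)$-universal.
\end{theorem}

Following Thomason~\cite{Thomason}, call $\Gamma$ \emph{$(p,\beta)$-jumbled} if $\big|e_\Gamma(X,Y)-p|X||Y|\big|\le\beta\sqrt{|X||Y|}$ for all $X$ and $Y$. We always have
\[
e_{\overline\Gamma}(X,Y)=|X||Y|-e_\Gamma(X,Y)-|X\cap Y|,
\]
so for $0<p\le1/2$ a $(p,\beta)$-jumbled graph is $\big(2(\beta+1)/p,\,p/2\big)$-mixed. The Paley graph of order $n$ has non-trivial eigenvalues $(-1\pm\sqrt n)/2$, and is therefore $\big(1/2,(\sqrt n+1)/2\big)$-jumbled. This gives the following corollary.

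\begin{corollary}\label{cor:paley}
Let $r\ge2$ and $0<p\le1/2$. Every $(p,\beta)$-jumbled graph on $n\ge(2r/p)^{6rk}(\beta+1)$ vertices is $(k,r)$-universal. In particular, so is every Paley graph of order at least $(4r)^{12rk}$.
\end{corollary}

This removes the logarithm from the exponent in the theorem of Conlon, Fox, and Sudakov~\cite{CFS}, and extends it to any number of colours. To our knowledge, these are the first explicit induced Ramsey graphs of order $2^{O(k)}$. We have not tried to optimize the constants.

Our last result concerns tilings. Each tile is required to be an induced subgraph, while edges between different tiles are allowed.

\begin{theorem}\label{thm:tiling}
Let $H$ be a graph with $k$ vertices, at least one edge, and independence number $\alpha$. Every $2$-colouring of the edges of an $(s,\delta)$-mixed graph on $n$ vertices contains at least
\[
\frac{n}{2k-\alpha}-\Big(\frac4\delta\Big)^{35k}s
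\]
vertex-disjoint monochromatic induced copies of $H$, all of the same colour.
\end{theorem}

When $H$ has no isolated vertices, the main term is best possible for every host, by the colouring in~\cite{BES}. In a Paley graph, and with high probability in $\mathbb G(n,1/2)$, the error term is $2^{O(k)}\sqrt n$. Hence the value $(1+o(1))n/(2k-\alpha)$ persists for induced tiles with up to $c\log n$ vertices. For fixed $H$, Theorem~\ref{thm:tiling} does not reach the threshold density of Theorem~\ref{thm:source}.

\subsection{The method}
The classical argument of Erd\H{o}s and Szekeres~\cite{ESz} yields many monochromatic copies of $K_{2k}$ in a mixed graph. We show that any subgraph with that many cliques contains every $k$-vertex graph as an induced subgraph of the host. To do so, we consider configurations that interpolate between a clique and an induced copy of $H$, and we maximize a weighted count over all of them. The maximizer turns out to contain the required copy. Neither containers nor regularity are needed.

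\subsection{Organization of the paper and notation}
Section~\ref{sec:outline} states the main lemmas and derives our theorems from them. The key step, Lemma~\ref{lem:embed}, is proved in Section~\ref{sec:embed}. Section~\ref{sec:super} contains two supersaturation results, Section~\ref{sec:ramsey} finds a mixed subgraph in a Ramsey graph, and Section~\ref{sec:cluster} supplies the last ingredient for tilings.

A \emph{labelled} $K_a$ is an ordered $a$-tuple of pairwise adjacent vertices, so every graph contains exactly one labelled $K_0$. We will often use that an induced subgraph of an $(s,\delta)$-mixed graph is again $(s,\delta)$-mixed.

\section{Outline of the proof}\label{sec:outline}

We first explain how cliques lead to induced copies. We then treat Ramsey graphs, and finally tilings.

\subsection{From cliques to induced copies}
Let $G$ be a colour class of $\Gamma$ in which a $2^{-O(k^2)}$ proportion of all $2k$-tuples are cliques. Then $G$ has many copies of $H$, and we would like to impose the non-edges of $H$ one at a time. To impose a non-edge $uv$, fix the images of all the other vertices. This leaves a set of candidates for $u$ and a set of candidates for $v$. If both sets have size at least $s$, then a $\delta$ proportion of the choices give a non-edge.

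The difficulty is that counting alone only shows that typical candidate sets have size $2^{-O(k^2)}n$, whereas we need $2^{-O(k)}n$. We therefore give a reward of $2^{O(k)}$ for each vertex of a configuration. In an optimal configuration, deleting a vertex cannot increase the density by more than this factor, so typical candidate sets are large. An optimal configuration might seem to omit some vertices of $H$. To prevent this we allow \emph{spare} vertices, adjacent to everything. The abundance of cliques forces the optimum to have at least $k$ vertices, and a spare vertex can be exchanged for a missing vertex of $H$ at no cost.

For tilings we need a partite form of this argument. A \emph{pattern} is a graph $P$ on $[m]$, with loops allowed. Its blow-up $P[\ell]$ has $m$ classes of $\ell$ vertices each. Two distinct vertices in classes $i$ and $j$, where possibly $i=j$, are adjacent when $ij\in E(P)$. Given a graph $G$ and sets $U_1,\dots,U_m\subset V(G)$, let $t(P[\ell],G)$ be the proportion of all maps $V(P[\ell])\to V(G)$ that send edges to edges and send class $i$ into $U_i$ for every $i$.

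\begin{lemma}\label{lem:embed}
Let $\Gamma$ be a graph on $n$ vertices whose complement is $(s,\delta)$-dense, let $G$ be a spanning subgraph of $\Gamma$, and let $U_1,\dots,U_m\subset V(\Gamma)$. Let $H$ be a graph on $k$ vertices with a homomorphism $\pi$ to a pattern $P$ on $[m]$. Suppose that, for some $0<\sigma\le1$,
\[
t(P[2k],G)\ge\sigma^k\qquad\text{and}\qquad s\le\sigma(\delta/2)^{2k}n.
\]
Then $\Gamma$ contains an induced copy of $H$ whose edges all lie in $G$, and in which each $v\in V(H)$ is mapped into $U_{\pi(v)}$.
\end{lemma}

When $P$ is a single vertex with a loop, $P[2k]=K_{2k}$ and every $H$ is allowed. The cliques are provided by a counting form of the Erd\H{o}s--Szekeres argument, in the spirit of~\cite{E62}.

\begin{lemma}\label{lem:cliques}
Let $\Gamma$ be an $(s,\delta)$-dense graph whose edges are coloured with $r$ colours. Let $\kappa=\delta/r$ and $L\ge s$, and let $a_1,\dots,a_r\ge0$ be integers. If $U\subset V(\Gamma)$ and $|U|\ge\kappa^{-(a_1+\dots+a_r)}L$, then for some colour $c$ the set $U$ contains at least $L^{a_c}$ labelled copies of $K_{a_c}$ in colour $c$.
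\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:mixed} assuming Lemmas~\ref{lem:embed} and~\ref{lem:cliques}]
Fix an $r$-colouring, and set $\kappa=\delta/r$ and $L=\kappa^{2rk}n\ge s$. Apply Lemma~\ref{lem:cliques} with $U=V(\Gamma)$ and every $a_c=2k$. It gives a colour class $G$ with
\[
t(K_{2k},G)\ge(L/n)^{2k}=\sigma^k,\qquad\text{where }\sigma=\kappa^{4rk}.
\]
As $r\ge2$, we have $\delta/2\ge\kappa$ and $4r+2\le5r$. Hence $\sigma(\delta/2)^{2k}n\ge\kappa^{5rk}n\ge s$. Lemma~\ref{lem:embed}, with $P$ a single loop and $U_1=V(\Gamma)$, now applies to every graph $H$ on $k$ vertices.
\end{proof}

\subsection{Ramsey graphs}
A Ramsey graph need not be mixed, but it has a large induced subgraph that is. Statements of this kind appear in~\cite{PR,FS08}. We include a proof of the form we need, which combines arguments of Erd\H{o}s and Szemer\'edi~\cite{ESzem} and of Erd\H{o}s and Hajnal~\cite{EH}.

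\begin{lemma}\label{lem:ramsey}
Let $C\ge3$ and $\log n\ge1000\log C$, and let $\Gamma$ be a $C$-Ramsey graph on $n$ vertices. Then there is a set $U$ with $|U|\ge\sqrt n$ such that $\Gamma[U]$ is $(s,C^{-13})$-mixed for $s=n^{-1/(78\log C)}|U|$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:ramsey}]
We may assume $k\ge1$, so that $\log n\ge1000\log C$. Take $U$ and $s$ from Lemma~\ref{lem:ramsey}, and let $\delta=C^{-13}$. Since $65\cdot78<10^4$, we have
\[
\log\frac{|U|}{s}=\frac{\log n}{78\log C}\ge65\,rk\log(rC)\ge5rk\log\frac r\delta.
\]
By Theorem~\ref{thm:mixed}, the graph $\Gamma[U]$ is $(k,r)$-universal, and hence so is $\Gamma$.
\end{proof}

\subsection{Tilings}
Fix $H$ as in Theorem~\ref{thm:tiling}, so $k\ge2$ and $\alpha\le k-1$, and fix a red/blue colouring of $E(\Gamma)$. A \emph{red tile} is an induced copy of $H$ whose edges are all red, and a \emph{blue tile} is defined likewise. The next two notions are induced versions of those introduced in~\cite{ACFMPY}.

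\begin{definition}
Let $z\in\mathbb N$. The coloured graph $\Gamma$ is \emph{$z$-rich} if, for all disjoint sets $X$ and $Y$ of size at least $z$, the set $X\cup Y$ contains a red tile with at least $\alpha$ vertices in $X$ or a blue tile with at least $\alpha$ vertices in $Y$.

For $m\in\mathbb N$, an \emph{$m$-cluster} is a set of at most $(2k-\alpha)m$ vertices that contains $m$ disjoint red tiles and also $m$ disjoint blue tiles.
\end{definition}

Richness will follow from Lemma~\ref{lem:embed} and a two-set version of Lemma~\ref{lem:cliques}.

\begin{lemma}\label{lem:books}
Let $\Gamma$ be an $(s,\delta)$-dense graph whose edges are coloured red and blue. Let $\kappa=\delta/4$ and $L\ge s$, and let $a_1,\dots,a_4\ge0$ be integers. If $X$ and $Y$ are disjoint sets of size at least $\kappa^{-(a_1+\dots+a_4)}L$, then one of the following holds:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
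\item $X$ contains at least $L^{a_1}$ labelled red copies of $K_{a_1}$;
\item $Y$ contains at least $L^{a_2}$ labelled blue copies of $K_{a_2}$;
\item $Y$ contains at least $L^{a_3}$ labelled red copies of $K_{a_3}$, each with at least $L$ common red neighbours in $X$;
\item $X$ contains at least $L^{a_4}$ labelled blue copies of $K_{a_4}$, each with at least $L$ common blue neighbours in $Y$.
\end{enumerate}
\end{lemma}

\begin{corollary}\label{cor:rich}
If $\Gamma$ is $(s,\delta)$-mixed and $z\ge(4/\delta)^{34k}s$, then $\Gamma$ is $z$-rich.
\end{corollary}

\begin{proof}
It is enough to consider disjoint sets $X$ and $Y$ of size exactly $z$. We work in $\Gamma[X\cup Y]$, which has $2z$ vertices. Set
\[
\kappa=\delta/4,\qquad L=\kappa^{8k}z\ge s,\qquad \sigma=(L/2z)^4=\kappa^{32k}/16.
\]
Since $k\ge2$, we have $\sigma(\delta/2)^{2k}\cdot2z=4^k\kappa^{34k}z/8\ge s$, which is the second condition of Lemma~\ref{lem:embed}.

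Apply Lemma~\ref{lem:books} with every $a_i=2k$. By symmetry, we may assume that outcome (1) or (3) holds. Let $G$ be the red graph. In outcome (1), take $P$ to be a single loop and $U_1=X$. Then $t(P[2k],G)\ge(L/2z)^{2k}\ge\sigma^k$, and Lemma~\ref{lem:embed} gives a red tile inside $X$.

In outcome (3), let $P$ consist of the edge $12$ and a loop at $2$, and take $U_1=X$ and $U_2=Y$. Then $t(P[2k],G)\ge(L/2z)^{4k}=\sigma^k$. Let $\pi$ send a largest independent set of $H$ to $1$, and all other vertices to $2$. Lemma~\ref{lem:embed} gives a red tile with $\alpha$ vertices in $X$.
\end{proof}

The clusters constructed in~\cite{ACFMPY} waste a small proportion of their vertices. The following refinement of that construction wastes none, which is why the error in Theorem~\ref{thm:tiling} is linear in $s$.

\begin{lemma}\label{lem:cluster}
Suppose that $\Gamma$ is $z$-rich, and let $M=(2k+2)z$. The union of any $2M$ disjoint tiles, of which $M$ are red and $M$ are blue, contains a $z$-cluster or a $2z$-cluster.
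\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tiling} assuming Lemmas~\ref{lem:embed}, \ref{lem:books}, and~\ref{lem:cluster}]
Let $z=\lceil(4/\delta)^{34k}s\rceil$. By Corollary~\ref{cor:rich}, the graph $\Gamma$ is $z$-rich. Choose a maximal family of disjoint clusters. For some $m\ge0$, their union has at most $(2k-\alpha)m$ vertices and contains $m$ disjoint tiles of each colour.

Among the remaining vertices, choose a maximal family of disjoint monochromatic tiles. By richness, fewer than $2z$ vertices are left over. By Lemma~\ref{lem:cluster} and the maximality of the family of clusters, one colour appears on fewer than $M$ of these tiles. If the other colour appears on $m'$ of them, then
\[
n\le(2k-\alpha)m+km'+kM+2z.
\]
Since $2k-\alpha\ge k\ge2$, the number of disjoint tiles in the latter colour is at least
\[
m+m'\ge\frac n{2k-\alpha}-(2k+3)z\ge\frac n{2k-\alpha}-\Big(\frac4\delta\Big)^{35k}s.
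\]
The last step uses $z\le2(4/\delta)^{34k}s$ and $2(2k+3)\le8^k\le(4/\delta)^k$.
\end{proof}

\section{Proof of Lemma~\ref{lem:embed}}\label{sec:embed}

We make precise the maximization described in Section~\ref{sec:outline}.

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Set $\gamma=\delta/2$ and $\theta=\sigma\gamma^k$. Then $0<\theta<1$ and
\begin{equation}\label{eq:s}
s\le\theta\gamma^kn.
\end{equation}

A \emph{configuration} $F$ consists of:
\begin{itemize}
\item a set $S\subset V(H)$, in which each vertex $v$ has \emph{type} $\pi(v)$;
\item a set $N$ of pairs of distinct vertices of $S$ that are non-adjacent in $H$;
\item a set of further vertices, called \emph{spare}, each with a type in $[m]$.
\end{itemize}
We require that $F$ has at most $2k$ vertices of each type, and we write $v(F)$ for its total number of vertices. The \emph{edges} of $F$ are the edges of $H[S]$, together with all pairs of distinct vertices that include a spare vertex and whose types $i,j$ satisfy $ij\in E(P)$.

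Let $t(F)$ be the probability that a uniformly random map from the vertices of $F$ to $V(\Gamma)$ satisfies the following conditions:
\begin{enumerate}[label=(\alph*)]
\item\label{c:a} each vertex of type $i$ is sent into $U_i$;
\item\label{c:b} each edge of $F$ is sent to an edge of $G$;
\item\label{c:c} each pair in $N$ is sent to an edge of $\overline\Gamma$.
\end{enumerate}
Define the \emph{value} of $F$ by
\[
\Phi(F)=\theta^{-v(F)}\,\gamma^{-|N|}\,t(F).
\]
Up to renaming the spare vertices there are finitely many configurations. Let $F$ be one of maximum value and, subject to this, with $|S|+|N|$ as large as possible.

The configuration with $S=\emptyset$ and $2k$ spare vertices of each type is $P[2k]$. Therefore
\begin{equation}\label{eq:value}
\Phi(F)\ge\theta^{-2km}\sigma^k,
\end{equation}
and in particular $t(F)>0$.

\begin{claim}\label{cl:S}
$S=V(H)$.
\end{claim}

\begin{proof}
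Since $t(F)\le1$ and $|N|\le k^2$, inequality~\eqref{eq:value} gives
\[
\theta^{2km-v(F)}\ge\sigma^k\gamma^{k^2}=\theta^k.
\]
Thus $v(F)\ge2km-k$. As no type has more than $2k$ vertices, every type has at least $k$.

Suppose that some $v\in V(H)$ is not in $S$. Then $|S|\le k-1$, so $F$ has a spare vertex $w$ of type $\pi(v)$. Form $F'$ by deleting $w$ and adding $v$ to $S$, leaving $N$ unchanged. Because $\pi$ is a homomorphism, every neighbour of $v$ in $F'$ is a neighbour of $w$ in $F$. Moreover, no pair in $N$ contains $v$. After identifying $v$ with $w$, the conditions defining $t(F')$ are therefore a subset of those defining $t(F)$. Hence $\Phi(F')\ge\Phi(F)$ while $|S|+|N|$ has increased, a contradiction.
\end{proof}

\begin{claim}\label{cl:N}
$N$ contains every pair of distinct non-adjacent vertices of $H$.
\end{claim}

\begin{proof}
Suppose that $uv$ is such a pair and $uv\notin N$. Let $F-u$ be the configuration obtained by deleting $u$, along with the at most $k-2$ pairs of $N$ that contain it. Define $F-v$ similarly. By the maximality of $\Phi(F)$,
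\begin{equation}\label{eq:ratio}
\max\big\{t(F-u),\,t(F-v)\big\}\le\theta^{-1}\gamma^{-(k-2)}\,t(F).
\end{equation}

Reveal the random map on all vertices of $F$ other than $u$ and $v$. Let $E$ be the event that all conditions involving only those vertices hold. Let $A_u\subset V(\Gamma)$ be the set of images of $u$ that satisfy every condition involving $u$, and define $A_v$ in the same way. No condition involves both $u$ and $v$, so these sets are determined by what we have revealed, and
\[
t(F)=\frac{\Ex\big[\one_E|A_u||A_v|\big]}{n^2},\qquad
t(F-u)=\frac{\Ex\big[\one_E|A_v|\big]}{n}.
\]
By~\eqref{eq:s} and~\eqref{eq:ratio}, the outcomes with $|A_u|<s$ contribute at most
\[
\frac sn\cdot t(F-u)\le\gamma^2\,t(F)\le\frac{t(F)}4
\]
to $t(F)$. The same bound holds for the outcomes with $|A_v|<s$. Thus at least half of $t(F)$ comes from outcomes in which both sets have size at least $s$. In those outcomes we have $e_{\overline\Gamma}(A_u,A_v)\ge\delta|A_u||A_v|$.

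Let $F'$ be obtained from $F$ by adding $uv$ to $N$. It follows that
\[
t(F')=\frac{\Ex\big[\one_E\,e_{\overline\Gamma}(A_u,A_v)\big]}{n^2}\ge\frac\delta2\,t(F)=\gamma\,t(F).
\]
So $\Phi(F')\ge\Phi(F)$ while $|S|+|N|$ has increased, which is again a contradiction.
\end{proof}

As $t(F)>0$, some map satisfies~\ref{c:a}--\ref{c:c}. By Claims~\ref{cl:S} and~\ref{cl:N}, it sends every edge of $H$ to an edge of $G$, and every non-edge of $H$ to an edge of $\overline\Gamma$. In particular it is injective on $V(H)$, and its restriction to $V(H)$ is the required induced copy.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:cliques} and~\ref{lem:books}}\label{sec:super}

Both proofs use a simple consequence of the definition. If $\Gamma$ is $(s,\delta)$-dense and $|U|\ge s$, then
\begin{equation}\label{eq:deg}
\text{fewer than $s$ vertices of $U$ have fewer than $\delta|U|$ neighbours in $U$.}
\end{equation}
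Indeed, the set $D$ of such vertices satisfies $e_\Gamma(D,U)<\delta|D||U|$ unless it is empty.

\begin{proof}[Proof of Lemma~\ref{lem:cliques}]
We use induction on $a_1+\dots+a_r$. If some $a_c$ is zero there is nothing to prove. Otherwise $|U|\ge L/\kappa\ge2s$, so by~\eqref{eq:deg} at least half of the vertices of $U$ have at least $\delta|U|$ neighbours in $U$. Each of them has at least $\kappa|U|$ neighbours in $U$ in some single colour. Hence there are a colour $c$ and a set $W\subset U$ with
\[
|W|\ge|U|/2r\ge\kappa|U|\ge L
\]
such that, for every $w\in W$, the neighbourhood $U_w$ of $w$ in $U$ in colour $c$ has size at least $\kappa|U|$.

Apply the induction hypothesis to each $U_w$, with $a_c$ decreased by one. If for some $w$ it returns a colour other than $c$, we are done. Otherwise each $U_w$ contains at least $L^{a_c-1}$ labelled copies of $K_{a_c-1}$ in colour $c$. Placing $w$ in front of each of them gives at least $|W|L^{a_c-1}\ge L^{a_c}$ labelled copies of $K_{a_c}$ in colour $c$.
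\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:books}]
We use induction on $a_1+\dots+a_4$. If some $a_i$ is zero, then outcome $(i)$ holds trivially. So assume that all $a_i$ are positive, which gives $|X|,|Y|\ge L/\kappa\ge8s$.

Call $y\in Y$ \emph{heavy} if it has at least $\kappa|X|$ red neighbours in $X$, and call $x\in X$ \emph{heavy} if it has at least $\kappa|Y|$ blue neighbours in $Y$. We claim that at least half of the vertices of one of the two sets are heavy. If not, the sets $X_0$ and $Y_0$ of non-heavy vertices satisfy $|X_0|>|X|/2$ and $|Y_0|>|Y|/2$. Counting red edges from $Y_0$ and blue edges from $X_0$, we get
\[
e_\Gamma(X_0,Y_0)<\kappa|X||Y_0|+\kappa|X_0||Y|\le\delta|X_0||Y_0|,
\]
which is impossible since $\Gamma$ is $(s,\delta)$-dense. The statement is symmetric under exchanging the two sets and the two colours simultaneously, so we may assume that at least half of $Y$ is heavy.

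By~\eqref{eq:deg}, at least $|Y|/4$ heavy vertices of $Y$ have at least $\delta|Y|$ neighbours in $Y$. Hence there are a colour $c$ and a set $W\subset Y$ of heavy vertices, with $|W|\ge|Y|/8\ge\kappa|Y|\ge L$, such that each $w\in W$ has at least $\kappa|Y|$ neighbours in $Y$ in colour $c$. Let $Y_w$ be the set of these neighbours, and let $X_w$ be the red neighbourhood of $w$ in $X$.

Set $i=2$ if $c$ is blue, and $i=3$ if $c$ is red. Apply the induction hypothesis to each pair $(X_w,Y_w)$, with $a_i$ decreased by one. Any outcome other than $(i)$ also holds for $(X,Y)$. If outcome $(i)$ holds for every $w\in W$, then placing $w$ in front of each clique found in $Y_w$ gives at least $L^{a_i}$ labelled copies of $K_{a_i}$ in colour $c$. When $i=3$, each of them keeps its $L$ common red neighbours, because these lie in $X_w$. Thus outcome $(i)$ holds for $(X,Y)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:ramsey}}\label{sec:ramsey}

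If no large set is mixed, then every large set contains a very sparse or very dense pair. We show that each such pair increases the product of the clique and independence numbers by a constant factor, and that this cannot happen many times.

\begin{proof}[Proof of Lemma~\ref{lem:ramsey}]
Set
\[
\delta=C^{-13},\qquad J=\lceil12\log C\rceil,\qquad\rho=n^{-1/(6J)},\qquad h=C\log n.
\]
Using $C\ge3$ and $\log n\ge1000\log C$, one checks that $14\le J\le13\log C\le5C$ and
\begin{equation}\label{eq:par}
\rho\le\tfrac14,\qquad\rho\sqrt n\ge4h,\qquad(3/2)^J>16C^2,\qquad4\sqrt\delta\,C\le\frac1{6J}.
\end{equation}
Since $\rho\le n^{-1/(78\log C)}$, it suffices to find a set $U$ with $|U|\ge\sqrt n$ such that $\Gamma[U]$ is $(\rho|U|,\delta)$-mixed. Suppose that there is none.

For a set $U$, let $\alpha(U)$ and $\omega(U)$ be the independence and clique numbers of $\Gamma[U]$, and let $f(U)=\alpha(U)\omega(U)$.

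\begin{claim}\label{cl:f}
If $0\le j\le J$ and $|U|\ge n^{1/2+j/(2J)}$, then $f(U)\ge(3/2)^j(\log n)^2/16$.
\end{claim}

\begin{proof}
Write $a=\alpha(U)$ and $b=\omega(U)$. The Erd\H{o}s--Szekeres bound~\cite{ESz} gives
\[
|U|\le\binom{a+b}a=\sum_{i\ge0}\binom ai\binom bi\le\bigg(\sum_{i\ge0}\frac{(ab)^{i/2}}{i!}\bigg)^2=e^{2\sqrt{ab}},
\]
which proves the case $j=0$.

Now let $j\ge1$. As $\Gamma[U]$ is not $(\rho|U|,\delta)$-mixed, there are sets $X,Y\subset U$ of size at least $\rho|U|$ with fewer than $\delta|X||Y|$ edges between them, in either $\Gamma$ or $\overline\Gamma$. The function $f$ is unchanged by complementation, so assume that this happens in $\Gamma$.

Let $X'$ be the set of vertices of $X$ with at most $2\delta|Y|$ neighbours in $Y$. Then $|X'|\ge|X|/2\ge\rho^3|U|$. Let $I$ be a largest independent set in $X'$, so $|I|\le h$. At least half of the vertices of $Y$ have at most $4\delta|I|$ neighbours in $I$. Since $|Y|\ge4h$ by~\eqref{eq:par}, at least $|Y|/4$ of these lie outside $I$.

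We have $x\log(e/x)\le2\sqrt x$ for $0<x\le1$. Together with~\eqref{eq:par}, this shows that the number of subsets of $I$ of size at most $4\delta|I|$ is at most
\[
\Big(\frac e{4\delta}\Big)^{4\delta|I|}\le e^{4\sqrt\delta h}\le\frac1\rho.
\]
Hence there is a set $Y'\subset Y\setminus I$, with $|Y'|\ge\rho|Y|/4\ge\rho^3|U|$, whose vertices all have the same neighbourhood $Z$ in $I$, where $|Z|\le4\delta|I|\le|I|/2$.

The union of $I\setminus Z$ and an independent set in $Y'$ is independent. Thus $\alpha(U)\ge\alpha(X')/2+\alpha(Y')$. Multiplying by $\omega(U)\ge\max\{\omega(X'),\omega(Y')\}$, we obtain
\[
f(U)\ge\tfrac12f(X')+f(Y').
\]
As $\rho^3=n^{-1/(2J)}$, the induction hypothesis applies to both $X'$ and $Y'$, and the claim follows.
\end{proof}

Apply Claim~\ref{cl:f} with $j=J$ and $U=V(\Gamma)$. By~\eqref{eq:par}, it gives $f(V(\Gamma))>h^2$. This contradicts the assumption that $\Gamma$ is $C$-Ramsey.
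\end{proof}

\section{Proof of Lemma~\ref{lem:cluster}}\label{sec:cluster}

We first try to overlay red tiles on a fixed family of blue ones. If this fails, richness lets us overlay blue tiles on red ones. If both attempts fail, one of the two families has few uncovered vertices, and we complete it to a cluster with unused tiles. For a family $\cA$ of tiles, we write $V(\cA)$ for the union of their vertex sets.

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
Call the $2M$ tiles in the statement \emph{original}. Let $X$ be the vertex set of $2z$ original blue tiles, and let $R$ be the vertex set of all the original red tiles. Let $\cA$ be a maximal family of disjoint red tiles in $X\cup R$, each with at least $\alpha$ vertices in $X$. If $|\cA|\ge2z$, then $X$ together with $2z$ members of $\cA$ has at most $2zk+2z(k-\alpha)$ vertices, and is a $2z$-cluster. So assume that $|\cA|<2z$.

Then $V(\cA)$ meets fewer than $2kz$ original red tiles, so at least $2z$ of them are \emph{untouched}, that is, disjoint from $V(\cA)$. Let $Y$ be the vertex set of $z$ untouched red tiles, and let $X'=X\setminus V(\cA)$. Let $\cC$ be a maximal family of disjoint blue tiles in $X'\cup Y$, each with at least $\alpha$ vertices in $Y$. If $|\cC|\ge z$, then $Y$ together with $z$ members of $\cC$ is a $z$-cluster. So assume that $|\cC|<z$.

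By the maximality of $\cA$ and $\cC$, the sets $X'\setminus V(\cC)$ and $Y\setminus V(\cC)$ contain neither kind of tile in the definition of richness. One of them therefore has fewer than $z$ vertices.

Suppose first that $|Y\setminus V(\cC)|<z$. Extend $\cC$ to a family of $z$ disjoint blue tiles, using original blue tiles outside $X$. Let $T$ be the union of this family with $Y$. Then $T$ contains $z$ disjoint tiles of each colour, and
\[
|T|=kz+|Y\setminus V(\cC)|<(k+1)z\le(2k-\alpha)z.
\]
So $T$ is a $z$-cluster.

Suppose instead that $|X'\setminus V(\cC)|<z$. Each member of $\cC$ has at most $k-\alpha$ vertices in $X'$, so
\[
|X'|<z+(k-\alpha)z\le2(k-\alpha)z.
\]
Extend $\cA$ to a family of $2z$ disjoint red tiles, using untouched red tiles. Let $T$ be the union of this family with $X$. Then $T$ contains $2z$ disjoint tiles of each colour, and $|T|=2kz+|X'|\le(2k-\alpha)\cdot2z$. So $T$ is a $2z$-cluster, which completes the proof.
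\end{proof}

\end{document}
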